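# On the onset of rain in a system of falling and coalescing spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a Poisson cloud of spherical drops that fall with a size-dependent velocity, such as the Stokes velocity, and merge on contact. Only the initial data are random. For deep clouds we determine the time at which the first raindrop appears and the time at which the cloud turns into rain, with a constant that is sharp as the volume fraction tends to zero. This proves, for the full many-particle dynamics, the "lucky droplet" criterion that Wilkinson obtained from a one-drop model. It also shows that instantaneous gelation occurs in a mechanical system at a fixed positive volume fraction.

## 1 Introduction

### 1.1 Background

A basic model of warm rain, simulated in [7, 13], consists of spheres that fall vertically and merge when they touch. If a sphere of radius $r$ has mass $r^3$ and velocity $r^\beta$, the mean-field approximation is Smoluchowski's equation with the kernel
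$$K(m,m')=\pi\big(m^{1/3}+m'^{1/3}\big)^2\,\big|m^{\beta/3}-m'^{\beta/3}\big|,\qquad\text{of homogeneity }\gamma=\frac{2+\beta}{3}.$$
Stokes' law gives $\beta=2$ and $\gamma=\frac43$. For kernels of this type with $\gamma>1$, the homogeneous equation loses mass instantaneously [3, 5, 6]. Simulations of finite mean-field systems indicate a gelation time that decays like a power of the logarithm of the number of particles [10].

In cloud physics the corresponding question is why a shower can begin long before a typical droplet has collided once. Telford [14] and Kostinski and Shaw [9] attributed this to a few lucky droplets. Wilkinson [15] computed that a single drop with independent exponential collision times runs away within a small fraction $\tau$ of the mean time with probability about $\exp(-c\tau^{-1/(\gamma-1)})$. He then predicted that the shower begins when
$$\mathcal N\exp\big(-c\tau^{-1/(\gamma-1)}\big)\approx1,\tag{1.1}$$
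where $\mathcal N$ is the number of droplets collected by a drop that crosses the whole cloud.

These arguments neglect the geometry of the system. In the mechanical model nothing mixes the drops. Large drops merge with each other, and they leave empty channels in which other drops cannot grow, an effect observed in [13]. Our aim is to prove that instantaneous gelation and the criterion (1.1) nevertheless hold in this model.

### 1.2 Main results

**Definition 1.1** (Dynamics). A drop is a closed ball in $\mathbb R^3$. A drop of radius $r$ has mass $r^3$ and moves with velocity $r^\beta e_3$, where the third coordinate is the depth. Two drops that meet are replaced by one drop with their total mass, centred at their centre of mass. This is repeated until no two drops meet. Simultaneous mergers are ordered by an arbitrary measurable rule.

**Assumption 1.2.** Fix $\beta\in(1,2]$, $\kappa\ge1$, and a probability measure $\nu$ on an interval $[1,b]$ that is not a Dirac mass. The centres and masses of the initial drops, called *droplets*, form a Poisson process on $[0,W]^2\times[0,H]\times[1,b]$ with intensity $\rho\,dx\,\nu(dv)$. We set
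$$D=\rho H,\qquad N=\rho W^2H,\qquad\text{and assume } D\le W\le D^\kappa .$$

The volume fraction is of order $\rho$, the mean collision time is of order $1/\rho$, and $D$ is the depth of the cloud in mean free paths. Define
$$\Psi(h)=\int(e^{hv}-1)\,\nu(dv),\qquad A=\int_0^\infty\Psi(h)^{-1/\gamma}\,dh,\qquad t_*=\frac{(\gamma-1)^{\gamma-1}}{\pi}\Big(\frac A\gamma\Big)^{\gamma},$$
$$T(\mathcal N)=\frac{t_*}{\rho\,(\log\mathcal N)^{\gamma-1}} .$$
"With high probability" (w.h.p.) means with probability tending to one as $D\to\infty$, uniformly in $W$ and in $\rho\in(0,\rho_0]$.

**Theorem 1.3** (The first raindrop). *For every $\varepsilon\in(0,1)$ there are $\rho_0,C>0$ such that w.h.p.:*

*(a) at time $(1-\varepsilon)T(N)$ every drop has mass at most $C\log N$;*

*(b) at time $(1+\varepsilon)T(N)$ some drop has mass at least $D^{3-\varepsilon}$;*

*(c) no drop ever has mass greater than $CD^3$.*

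**Theorem 1.4** (Onset of the shower). *There is $c_0>0$ such that for every $\varepsilon\in(0,1)$ there is $\rho_0>0$ for which w.h.p.:*

*(a) at time $(1-\varepsilon)T(D^3)$ the droplets that have taken part in a merger carry at most a fraction $\varepsilon$ of the total mass;*

*(b) at time $(1+\varepsilon)T(D^3)$ the drops of mass at least $D^{3-\varepsilon}$ carry at least a fraction $c_0$ of the total mass;*

*(c) if in addition $\rho\log D\le\rho_0$, the fraction in (b) is at least $1-\varepsilon$.*

*Remark 1.5.* Theorem 1.4 is the criterion (1.1) with $\mathcal N=D^3$, for collision efficiency one. For Stokes' law and fixed small $\rho$, the onset time is of order $(\log D)^{-1/3}$, so gelation is instantaneous in the limit. We do not know whether the extra condition in (c) is necessary.

*Remark 1.6.* The condition $\beta>1$ is sharp. Let $0<\beta\le1$. By Lemma 2.1 below, if $k$ droplets form a drop by time $\tau/\rho$, they start in a cylinder around any one of them that contains on average at most $Ck(\rho+\tau)$ droplets. Such a drop therefore exists with probability at most $N(C\rho+C\tau)^{k-1}$. For small $\rho$ and $\tau$, all masses thus remain $O(\log N)$ up to time $\tau/\rho$.

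The closest rigorous results concern other models. For the mean-field Marcus–Lushnikov process, instantaneous gelation was proved by Jeon [8], and logarithmic upper bounds on the gelation time by Rezakhanlou [12]. Explosion in a lattice model of randomly moving clusters is studied in [1]. Nota and Velázquez [11] treat one sphere that moves with constant speed through fixed obstacles and absorbs them. We know of no earlier proof of gelation for the system of Definition 1.1.

The proof has three parts. First, we bound the probability of fast growth, for all merger histories at once, by a comparison function that is subadditive in the mass. Second, we construct a lucky drop with the matching probability, in a way that the rest of the cloud cannot disturb. Third, we use the rarity of large drops to show that they cannot starve each other, and a covering argument to show that they sweep the cloud.

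For equal droplet masses, the rate function (2.2) is the one found in [15]. The first-order approximation of the growth of a large drop appears in [7], and a comparison function for the kinetic equation is built from it in [4]. Displacement bounds like Lemma 2.1 are used for a single sphere in [11].

Section 2 contains the proofs, apart from one auxiliary construction given in the appendix.

## 2 Proof of the main theorems

### 2.1 Scaling and formal approximation

Let $n=\log N$ for Theorem 1.3 and $n=3\log D$ for Theorem 1.4. In both cases $3\log D\le n\le(2\kappa+1)\log D$. From now on we measure masses in units of $n$, radii and horizontal lengths in units of $n^{1/3}$, depths in units of $n^{1/3}/\rho$, and time in units of $n^{1-\gamma}/\rho$.

Write $x=(y,z)\in\mathbb R^2\times\mathbb R$. A drop with centre $X=(Y,Z)$ and radius $r$ is now a ball for the norm $\|x\|=(|y|^2+z^2/\rho^2)^{1/2}$. It still has mass $r^3$ and speed $r^\beta$. The droplets have masses $v/n$ and intensity $n\,dx\,\nu(dv)$ in
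$$\Lambda=[0,w]^2\times[0,L],\qquad L=Dn^{-1/3}\le w=Wn^{-1/3},\qquad|\Lambda|=N/n .$$
Let $\mu$ be their initial mass distribution. In both theorems the critical time is now $t_*$.

Formally, multiplying the intensity by $e^{hv}$ costs an entropy $n(h\Psi'(h)-\Psi(h))$ per unit volume. In the modified medium a drop grows according to $\dot m=\pi m^\gamma\Psi'(h)$. The cheapest way to reach $m=\infty$ at a given time $t$ is to take
$$h=h_s(m):=\Psi^{-1}\Big(\frac{s}{\pi m^\gamma}\Big),\tag{2.1}$$
with a Lagrange multiplier $s$. Since $\int_0^\infty h_s\,dm=A(s/\pi)^{1/\gamma}$, this suggests a probability $e^{-nJ(t)}$ per unit volume, where
$$J(t):=\sup_{s\ge0}\Big[\int_0^\infty h_s(m)\,dm-st\Big]=\Big(\frac{t_*}{t}\Big)^{1/(\gamma-1)} .\tag{2.2}$$
Propositions 2.4 and 2.6 make this rigorous.

**Notation and conventions.** We regard a drop also as the set of its droplets, and we include drops that exist only for an instant during simultaneous mergers. As sets, two drops are nested or disjoint. The words "meets" and "covers" refer to the balls. To *follow* a drop means to consider the successive drops that contain it.

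A drop is *$R$-primary* if its radius is at least $R$ and both its parents have radius less than $R$. Such drops are pairwise disjoint and have mass less than $2R^3$. If $R$ exceeds the radii of all droplets, every drop of radius at least $R$ contains an $R$-primary drop.

Constants never depend on $n$, $w$ or $\rho$. We always take $n$ large. "For small $\rho$" means for $\rho$ below a threshold independent of $n$.

### 2.2 Estimates for the trajectories

**Lemma 2.1** (Displacement). *A new drop meets both its parents. If a drop is followed from $(X,r)$ at time $t_1$ to $(X',r')$ at time $t_2$, then*
$$\Big\|X'-X-e_3\int_{t_1}^{t_2}r(\tau)^\beta\,d\tau\Big\|\le6(r'-r).\tag{2.3}$$
*In particular, if a droplet starting at $(y,z)$ belongs at time $t$ to the drop $(Y,Z,r)$, then*
$$|Y-y|\le6r,\qquad|Z-z|\le tr^\beta+6\rho r.\tag{2.4}$$
*Moreover, $Y$ is the centre of mass of the initial horizontal positions of the droplets in the drop.*

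*Proof.* Let drops of radii $r_1,r_2$ merge into one of radius $r$. The distance from the first centre to the new one is at most $(r_1+r_2)r_2^3/r^3$. This is at most $r_1+r$. It is also at most $6(r-r_1)$, because $r_2^3=r^3-r_1^3\le3r^2(r-r_1)$. Summing over the mergers gives (2.3). The last claim holds because the free motion is vertical. ∎

**Lemma 2.2** (Sweeping). *Follow a drop from $(Y,Z,r)$ at time $t_1$ to $(Y',Z',r')$ at time $t_2$, and let $\sigma\le r$. If the initial position of a droplet satisfies*
$$|y-Y|\le r-6(r'-r)-6\sigma,\qquad Z<z<Z'-6\rho(r'-r)-t_2\sigma^\beta,$$
*then this droplet belongs to a drop of radius at least $\sigma$ before time $t_2$.*

*Proof.* Suppose the radius $\tilde r$ of its drop stays below $\sigma$. By (2.3) and continuity, $Z+\int_{t_1}^\tau r^\beta=z+\int_0^\tau\tilde r^\beta$ for some $\tau\in(t_1,t_2)$. After the mergers at time $\tau$, the two centres are at distance at most $|y-Y|+6(r'-r)+6\sigma\le r$. Hence the two drops coincide, a contradiction. ∎

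**Lemma 2.3.** *There is $C_1\ge1$ such that w.h.p. $\mu(B)\le C_1|B|$ for every axis-parallel box $B$ with sides at least $1$, and $\mu(B)\ge|B|/C_1$ for every such box in $\Lambda$ with sides at least $C_1$. On this event no radius ever exceeds $144\,C_1L$.*

*Proof.* Apply Poisson tail bounds to the at most $e^{Cn}$ lattice cubes of a large fixed side. For a drop with $r\ge1$, (2.4) then gives $r^3\le C_1(12r)^2L$. ∎

### 2.3 Upper bound for the probability of fast growth

**Proposition 2.4.** *Let $t>0$ and $0<j<J(t)$. There are $R_0,C\ge1$ such that, for small $\rho$, one can define for each unit lattice cube an event "the cube is active" with the following properties. It depends only on the droplets that start within distance $C$ of the cube. It has probability at most $Ce^{-nj}$. It occurs whenever a droplet from the cube belongs to an $R_0$-primary drop formed by time $t$.*

*Proof.* **Step 1: (The comparison function)** For $\bar h>0$ let $\hat h_s=\min\{h_s,\bar h\}$, with $\hat h_s(0)=\bar h$, and
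$$\Phi(m,\tau)=\max_{s\ge0}\Big[\int_0^m\hat h_s(u)\,du-s\tau\Big].$$
This function is nondecreasing in $m$ and nonincreasing in $\tau$. By scaling, $\Phi(m,\tau)=m\,\Phi(1,m^{\gamma-1}\tau)$. Hence $\Phi/m$ is nonincreasing in $m$, so $\Phi$ is subadditive in $m$. By (2.2) and monotone convergence we can fix $\bar h$ and $R_0\geq 1$ with $\Phi(R_0^3,t)>j$.

For $0\le m'\le m$ and $\tau'\le\tau$ there is $h\in[0,\bar h]$ with
$$\Phi(m,\tau)-\Phi(m',\tau')\le h\,(m-m')-\pi m'^\gamma(\tau-\tau')\Psi(h).\tag{2.5}$$
Indeed, take $s$ optimal for $(m,\tau)$ and $h=\hat h_s(m')$. Then $\hat h_s\le h$ on $[m',m]$ and $s\ge\pi m'^\gamma\Psi(h)$.

**Step 2: (Slicing the history)** Let $F$ be an $R_0$-primary drop formed at time $\tau\le t$. Fix an integer $k$ and $\sigma\in(0,1)$, and put $\Delta=\tau/k$. For $0\le i<k$ let $\mathcal P_i$ be the partition of $F$ into the drops present at time $i\Delta$, before the mergers at that time. Let $\mathcal P_k=\{F\}$.

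The sums below run over all pairs $(i,E)$ with $i\ge1$ and $E\in\mathcal P_i$ of radius $r\ge\sigma$. We suppress $i$ in the notation. Let $m=r^3$, and let $m'$ be the total mass of those parts of $E$ in $\mathcal P_{i-1}$ that have radius at least $\sigma$. Call the remaining droplets of $E$ *new*. Each droplet of $F$ is new for exactly one pair. By subadditivity, telescoping and (2.5), there are $h_E\in[0,\bar h]$ with
$$\Phi(R_0^3,t)\le\sum\big[\Phi(m,i\Delta)-\Phi(m',(i-1)\Delta)\big]\le\sum\big[h_E(m-m')-\pi m'^\gamma\Delta\,\Psi(h_E)\big].\tag{2.6}$$

**Step 3: (Locating the new droplets)** In this step the constants do not depend on $k$ or $\sigma$. Let $E_1$ be the heaviest part of $E$ in $\mathcal P_{i-1}$, let $m_1$ be its mass, and put $q=(m-m_1)^{1/3}$.

During the time step the radius of the drop containing $E_1$ grows by at most $q$. Any other part stays in drops of radius at most $q$ until it joins that drop. By (2.3), at time $(i-1)\Delta$ the centres of all parts lie in a vertical cylinder of radius $r+13q$ and height $\Delta(r^\beta+q^\beta)+28\rho r$. By (2.4), the new droplets start in a cylinder $C_E$ of radius $r+13q+6\sigma$ and height $\Delta(r^\beta+q^\beta)+40\rho r+2t\sigma^\beta$.

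Either $m'\ge m_1$ or $m_1<\sigma^3$, so $r-m'^{1/3}\le q+\sigma$. Using $\sigma\le r$ and $\beta\le2$, we obtain
$$|C_E|-\pi m'^\gamma\Delta\le\frac Ck\,r^{1+\beta}q+Cm\,(\rho+\sigma^{\beta-1}).$$
If $m_l$ are the masses of the parts of $E$, concavity of $u\mapsto u^{\gamma-1}$ gives
$$m^\gamma-\sum_lm_l^\gamma\ge m\,(m^{\gamma-1}-m_1^{\gamma-1})\ge(\gamma-1)\,m^{\gamma-1}q^3.$$
The left side is nonnegative for every $E\in\mathcal P_i$, whatever its radius, and it telescopes. Therefore $\sum m^{\gamma-1}q^3\le C$. We also have $\sum m+\sum m^\gamma\le Ck$. Hölder's inequality gives
$$\sum r^{1+\beta}q\le\Big(\sum m^{\gamma-1}q^3\Big)^{1/3}\Big(\sum m^\gamma\Big)^{2/3}\le Ck^{2/3},$$
and so
$$\sum\big(|C_E|-\pi m'^\gamma\Delta\big)_+\le Ck^{-1/3}+Ck(\rho+\sigma^{\beta-1}).\tag{2.7}$$

**Step 4: (Conclusion)** Let $h=\max_Eh_E\mathbf 1_{C_E}$. Then $\int h\,d\mu\ge\sum h_E(m-m')$ and $\int\Psi(h)\,dx\le\sum\Psi(h_E)|C_E|$. Choose $k$ large, and then $\sigma$ and $\rho$ small. By (2.6) and (2.7),
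$$\int h\,d\mu-\int_{\mathbb R^3}\Psi(h)\,dx\ge j,\tag{2.8}$$
with a fixed positive margin.

There are at most $2kR_0^3\sigma^{-3}$ cylinders, all within a bounded distance of the initial position of any droplet of $F$. Replace each by the union of the cells of a fine grid that it meets, and round each $h_E$ up to a fine grid. This does not decrease the first integral, and it increases the second arbitrarily little. So, given the cube, (2.8) holds for some $h$ in a deterministic family of bounded cardinality.

Call the cube active if (2.8) holds for a member of this family. Since $\mathbb E\exp(n\int h\,d\mu)=\exp(n\int_\Lambda\Psi(h)\,dx)$, each member satisfies (2.8) with probability at most $e^{-nj}$. ∎

**Corollary 2.5.** *Let $t>0$ and $0<j<J(t)$. There are $R_0,C\ge1$ such that, for small $\rho$, w.h.p. at most $|\Lambda|e^{-nj}$ of the drops formed by time $t$ are $R_0$-primary. Moreover, for all $y\in\mathbb R^2$ and $R\in[1,L]$, at most*
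$$k(R):=C(1+R^2Le^{-nj})$$
*of them have their horizontal centre within $30R$ of $y$.*

*Proof.* Apply Proposition 2.4 with $j'\in(j,J(t))$. By (2.4) and Lemma 2.3, each cube contributes droplets to a bounded number of $R_0$-primary drops. The first claim follows from Markov's inequality.

The second claim concerns a column of $V\le CR^2L$ cubes, which splits into boundedly many independent families. A family has more than $u=K+Ve^{-nj}$ active cubes with probability at most $(CVe^{-nj'}/u)^u\le(Ce^{-n(j'-j)})^K$. For large $K$ we can sum this over the at most $e^{Cn}$ relevant integer values of $y$ and $R$. ∎

### 2.4 Construction of a lucky drop

**Proposition 2.6.** *Let $t>0$, $j>J(t)$ and $R_1\ge1$. There is a cube $Q$ such that, for small $\rho$, each translate of $Q$ in $\Lambda$ has an event "the translate is lucky" with the following properties. It depends only on the droplets of the translate and has probability at least $e^{-nj}$. On this event, whatever the configuration outside, one of these droplets belongs at time $t$ to a drop of radius at least $R_1$.*

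*Proof.* **Step 1: (The funnel)** Choose $t'<t$ with $J(t')<j$. Let $s$ be the maximiser in (2.2) for $t'$, and put $g=\Psi'(h_s)$. Since $1+\Psi\le\Psi'\le b(1+\Psi)$, the function $g(m)$ is comparable to $1+m^{-\gamma}$. Differentiation in $s$ gives
$$\int_0^\infty\frac{dm}{\pi m^\gamma g}=t',\qquad\int_0^\infty f\,dm=J(t'),\qquad\text{where } f:=h_s-\frac{\Psi(h_s)}g .$$
Both $f$ and $g$ are decreasing.

Fix a small $\eta>0$. Constants without a subscript do not depend on $\eta$. Put
$$\delta=\max\Big\{\rho^{1/8},\frac1{\log n}\Big\},\qquad\sigma=n^{-1/6},\qquad r_i=(1+\eta)^i\delta,\qquad g_i=g(r_i^3),\qquad l_i=\frac{3\eta r_i}{\pi g_i}.$$
Let $z_0=0$ and $z_{i+1}=z_i+l_i$, and let $I$ be the first index with $r_I\ge2R_1$. Comparison with the two integrals gives
$$\sum_{i<I}l_ir_i^{-\beta}\le(1+C\eta)t',\qquad\sum_{i<I}3\eta r_i^3f(r_i^3)\le(1+C\eta)J(t').\tag{2.9}$$
Since $g_i\le C\delta^{-4}$, we also have, uniformly in $i$,
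$$g_i(\rho+\sigma^{\beta-1})\le C\rho^{1/2}+o(1),\qquad\frac{\rho r_i+\sigma^\beta}{l_i}\le C_\eta\rho^{1/2}+o(1).\tag{2.10}$$

Define
$$F_i=\{|y|\le(1+\sqrt\eta)r_i,\ z_i\le z<z_{i+1}\},\qquad V=\{|y|\le2\delta,\ -2\delta^3\le z<0\}.$$
The set $V\cup\bigcup_{i<I}F_i$ is uniformly bounded. By (2.4) we can choose $Q$ so large that, up to time $t$, any drop of radius less than $R_1$ with a droplet from this set consists of droplets from $Q$.

**Step 2: (The event)** On $Q\setminus V$, let $\tilde{\mathbb P}$ be the Poisson law whose intensity is multiplied by $e^{h_s(r_i^3)v}$ on $F_i$, for each $i<I$. The mean mass density on $F_i$ is then $g_i$. Consider two conditions on the droplets of $Q\setminus V$.

(E1) Every vertical cylinder of radius $12\sigma$ and height $8t\sigma^\beta+24\rho\sigma$ carries mass less than $\sigma^3$.

(E2) For all $i<I$, $Y\in\eta r_i\mathbb Z^2$ and $u\in\eta r_i\mathbb N$ with $u\ge r_i/2$ and $|Y|+u\le(1+\sqrt\eta)r_i$, both cylinders
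$$C_i^\pm(Y,u)=\{|y-Y|\le u,\ z_i\mp\eta l_i\le z\le z_{i+1}\pm\eta l_i\}$$
carry mass $(1+O(\eta))\,3\eta r_iu^2$. The horizontal centre of mass of the droplets in $C_i^-(Y,u)$ is within $\eta r_i$ of $Y$.

Both hold with $\tilde{\mathbb P}$-probability tending to one. For (E1), each cylinder lies in one of $n^C$ boxes of comparable volume. By (2.10) their mean mass is a small multiple of $\sigma^3$, so each carries mass $\sigma^3$ or more with probability at most $e^{-c\sqrt n}$. For (E2), note that $\pi u^2l_ig_i=3\eta r_iu^2$ and that consecutive $g_i$ are comparable. There are $O_\eta(\log\log n)$ cylinders, each with at least $c_\eta n\delta^3$ droplets on average, so Chebyshev's inequality applies.

By (2.9), the relative entropy of $\tilde{\mathbb P}$ with respect to $\mathbb P$ is
$$\mathrm{Ent}=n(1+\sqrt\eta)^2\sum_{i<I}3\eta r_i^3f(r_i^3)\le n(1+C\sqrt\eta)J(t').$$
Every event $\mathcal E$ satisfies the entropy inequality $\tilde{\mathbb P}(\mathcal E)\log(1/\mathbb P(\mathcal E))\le\mathrm{Ent}+\log2$. Call $Q$ lucky if (E1), (E2) and the independent event on $V$ from Lemma A.1 occur. For small $\eta$ this has probability at least $e^{-nj}$.

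**Step 3: (The seed)** Let $Q$ be lucky, and suppose that no droplet of $Q$ is in a drop of radius at least $R_1$ at time $t$. By (E1) and (2.4), up to time $t$ no $\sigma$-primary drop consists of droplets from $Q\setminus V$. Hence all drops made of such droplets have radius less than $\sigma$.

By the choice of $Q$, this applies to every drop without droplets from $V$ that either contains a droplet from some $F_i$ or merges with a drop containing droplets from $V$. By (2.4), these small drops cannot reach the set $V'$ of Lemma A.1. So by time $1/n$ the droplets of $V$ have formed one drop, of radius $(1+O(\eta))\delta$ and with $|Y|\le\eta\delta$. We follow this drop.

**Step 4: (Descent through the funnel)** Stage $0$ begins now. Stage $i$ ends, and stage $i+1$ begins, when the depth of the centre first reaches or exceeds $z_{i+1}$. Let $\hat r_i$ and $Y_i$ be the radius and horizontal centre at the start of stage $i$. We prove by induction that
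$$|\hat r_i-r_i|+|Y_i|\le\tfrac12\sqrt\eta\,r_i.\tag{2.11}$$

Assume (2.11). Choose $Y\in\eta r_i\mathbb Z^2$ within $\eta r_i$ of $Y_i$, and $u^\pm\in\eta r_i\mathbb N$ within $\eta r_i$ of $\hat r_i\pm30\eta r_i$. These are admissible in (E2).

As long as the radius has grown by at most $3\eta r_i$ in this stage, all droplets gained come from $C_i^+(Y,u^+)$. This follows from (2.3), (2.4) and (2.10), using for $i=0$ that $V$ holds no further droplets. By (E2), the growth is then less than $2\eta r_i$. A single merger adds less than $\sigma$, so the bound $3\eta r_i$ is never reached.

By (2.3), the stage therefore lasts at most $(1+C\sqrt\eta)l_ir_i^{-\beta}$, plus $C\delta$ if $i=0$. By (2.9) it ends before time $t$, if $\eta$ and $\delta$ are small.

By Lemma 2.2 and Step 3, all droplets of $C_i^-(Y,u^-)$ have joined our drop by the end of the stage. None joined in an earlier stage, since the droplets gained earlier start above depth $z_i+C(\rho r_i+\sigma^\beta)$. By (E2), the gained mass is thus $(1+O(\eta))3\eta r_i\hat r_i^2$, and its horizontal first moment about $Y_i$ is $O(\eta^2r_i^4)$. Hence
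$$\hat r_{i+1}-\hat r_i=\eta r_i+O(\eta^2r_i),\qquad Y_{i+1}-Y_i=O(\eta^2r_i).$$
Summing over the stages gives $|\hat r_{i+1}-r_{i+1}|+|Y_{i+1}|\le C\eta r_{i+1}$, which implies (2.11) for $i+1$. Thus $\hat r_I\ge R_1$ before time $t$, a contradiction. ∎

### 2.5 Growth in the presence of other large drops

A large drop may fall in the wake of others and stop growing. However, Corollary 2.5 leaves few candidates for the missing mass, so one of them must have grown.

**Lemma 2.7.** *On the events of Lemma 2.3 and Corollary 2.5, the following holds for a large constant $K$. Let $K\le R\le L$, $k=k(R)$ and $\Delta=KkR^{1-\beta}$. Suppose that at a time $\tau\le t-\Delta$ a drop of radius at least $R$ covers a point $(y,z)$ with $5KkR\le z\le L-5KkR$. Then by time $\tau+\Delta$ some drop of radius at least $2R$ has met*
$$B=\{(y',z'):|y'-y|\le12R,\ |z'-z|\le5KkR\}.$$

*Proof.* Suppose not, and follow the given drop until time $\tau+\Delta$. While its radius is below $2R$ it lies inside $B$, by (2.3). A new drop meets its parents, so the radius stays below $2R$.

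Divide $[\tau,\tau+\Delta]$ into $24$ equal intervals. In one of them the radius grows by at most $R/24$. Lemma 2.2 with $\sigma=R_0$ then gives a cylinder in $B$, of radius $R/2$ and height $KkR/48$, all of whose droplets join drops of radius at least $R_0$ by time $\tau+\Delta$. Its axis lies in $\Lambda$, so it carries mass at least $cKkR^3$.

For each of these droplets take the first drop of radius at least $R_0$ that contains it. By Lemma 2.1 this drop meets $B$, so its radius is below $2R$. The maximal drops so obtained are disjoint. Each contains an $R_0$-primary drop with horizontal centre within $30R$ of $y$, so there are at most $k$ of them. Thus $cKkR^3\le8kR^3$, which is false for large $K$. ∎

For $0<a<\frac1{13}$ we define
$$J(t_a)=1-11a,\qquad R_a=L^{1-13a},\qquad d_a=L^{1-a}.$$
Note that $t_a\downarrow t_*$ as $a\downarrow0$.

**Proposition 2.8.** *Suppose $\beta(1-13a)>1$. For small $\rho$, w.h.p.:*

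*(i) if $n=\log N$, there is a drop of radius at least $R_a$ at time $t_a$;*

*(ii) if $n=3\log D$, then for every $y\in[0,w]^2$ and $z\in[d_a,L]$, by time $t_a$ some drop of radius at least $R_a$ has met the set $\{|y'-y|\le30R_a,\ z-d_a\le z'\le z\}$.*

*Proof.* Use Corollary 2.5 with $t=t_a$ and $j=1-12a$. Since $e^n\ge L^3$, the sums over the radii $R=2^iR_1<R_a$ satisfy
$$\sum k(R)R^{1-\beta}\le CR_1^{1-\beta}+CL^{10a}R_a^{1-\beta}=CR_1^{1-\beta}+o(1),\qquad\sum k(R)R\le CL^{1-3a}.$$
Define $t'<t_a$ by $J(t')=1-10a$, and fix $R_1$ large. Suppose that by time $t'$ a drop of radius at least $R_1$ covers a point at distance at least $d_a/4$ from the top and bottom of $\Lambda$. Iterating Lemma 2.7 yields a drop of radius at least $R_a$ by time $t_a$. In the iteration the point moves by at most $24R_a$ horizontally and $o(d_a)$ vertically.

Now apply Proposition 2.6 with $t'$, $R_1$ and the exponent $1-9.5a$. By Lemma 2.1, each lucky translate provides, by time $t'$, a drop of radius at least $R_1$ that covers a point at bounded distance from the translate.

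In case (i), the middle third of $\Lambda$ contains at least $ce^n/n$ disjoint translates, so w.h.p. one of them is lucky.

In case (ii), tile $\Lambda$ by boxes with widths in $[R_a,2R_a]$ and heights in $[d_a/20,d_a/10]$. Each tile contains at least $cL^{3-27a}$ disjoint translates, each lucky with probability at least $L^{-3+28a}$. There are at most $L^C$ tiles, so w.h.p. each contains a lucky translate. Use the tile containing $(y,z-d_a/2)$. ∎

### 2.6 Proof of Theorems 1.3 and 1.4

*Proof of Theorem 1.3.* For $t=(1-\varepsilon)t_*$ we have $J(t)>1$. In Corollary 2.5 we can take $j>1$, so that $|\Lambda|e^{-nj}<1$. This proves (a). Part (b) is Proposition 2.8(i) with $a$ small, and (c) follows from Lemma 2.3. ∎

*Proof of Theorem 1.4(a).* Take again $t=(1-\varepsilon)t_*$ and $j>1$ in Corollary 2.5. By Lemma 2.3, the drops of radius at least $R_0$ have total mass at most $CL^3|\Lambda|e^{-nj}=o(|\Lambda|)$.

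By (2.4), if $k$ droplets form a drop by time $t$, they start in a cylinder of volume $C\frac kn(\rho+(k/n)^{\gamma-1})$ centred at any one of them. Call a droplet *$k$-crowded* if this cylinder contains at least $k-1$ other droplets. This has probability at most $[C\rho+C(k/n)^{\gamma-1}]^{k-1}$.

For small fixed $\theta$, the sum of these bounds over $2\le k\le\theta n$ is at most $C\rho+o(1)$. The events have bounded range of dependence. By Chebyshev's inequality, w.h.p. at most $(C\rho+o(1))N$ droplets lie in drops made of $2$ to $\theta n$ droplets.

The sum over $\theta n/2<k\le\theta n$ is exponentially small. Every drop with more than $\theta n$ droplets contains a drop whose size is in this range, and it has at most $R_0^3n$ droplets if its radius is below $R_0$. So these remaining drops hold $o(N)$ droplets w.h.p. ∎

*Proof of Theorem 1.4(b) and (c).* **Step 1: (Reduction)** Fix $\bar a\le\varepsilon/70$ with $\beta(1-13\bar a)>1$ and $t_f:=t_{2\bar a}\le(1+\varepsilon)t_*$. We consider only times up to $t_f$.

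By Corollary 2.5 with $j=1-23\bar a$, at time $t_f$ at most $|\Lambda|L^{-3+69\bar a}$ drops have radius at least $R_0$. Those among them of mass less than $L^{3-70\bar a}$ carry mass $o(|\Lambda|)$. The others have mass at least $D^{3-\varepsilon}$ in the original units.

Tile $\Lambda$ by boxes with sides in $[C_1,2C_1]$. Let $G$ be the union of the tiles containing the initial position of a droplet whose drop at time $t_f$ has radius less than $R_0$. By Lemma 2.3, it suffices to prove $|\Lambda\setminus G|\ge c|\Lambda|$ for (b), and that $|G|/|\Lambda|$ can be made arbitrarily small for (c).

**Step 2: (Clean discs)** Let $\eta\le\frac1{100}$. The *level* of a drop is the largest $q\in(1+\eta)^{\mathbb Z}$ not exceeding its radius. We consider only levels $q\ge L^{1/3}$.

At most one parent of a drop has the same level as the drop. So the drops of level $q$ form chains, which we call *runs*, each starting with a $q$-primary drop. There are at most $C|\Lambda|q^{-3}$ runs of level $q$.

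Let $(Y,Z^-)$ be the centre at the start of a run and $Z^+$ its depth at the end. By (2.3), throughout the run the centre is horizontally within $6\eta q$ of $Y$, and its depth lies in $[Z^--\rho q,Z^++\rho q]$. By Lemma 2.2 with $\sigma=R_0$, the set $G$ does not meet the cylinder
$$\{|y-Y|\le(1-7\eta)q,\ \ Z^-+C<z<Z^+-\rho q-C\}.\tag{2.12}$$
We call its horizontal sections *clean discs* of level $q$. All of them lie over a square of side $Cw$.

Let $a\le\bar a$, and follow the drop given by Proposition 2.8(ii) for a point $(y,z_0)$. Since $R_a^\beta/L\to\infty$, it reaches depth $2L$ before time $t_f$. By (2.3), when its radius is $r$, its centre $(Y',Z')$ satisfies
$$|Y'-y|\le36r,\qquad Z'\ge z_0-d_a-6\rho r.\tag{2.13}$$

Suppose that it reaches depth $z_1$ with radius at most $R'$. It starts at depth at most $z_0+\rho R'$ and passes through at most one run of each level. For each such run, including the jump into it, the depths crossed outside the range in (2.12) have measure at most $C(\rho q+1)$. Hence, for all $z\in[z_0,z_1]$ outside a set of measure $C_\eta(\rho R'+\log L)$,
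$$\text{some clean disc at depth $z$, of level $q\in[R_a/2,R']$, has its centre within $40q$ of $y$.}\tag{2.14}$$

**Step 3: (Proof of (b))** Take $\eta=\frac1{100}$, $a=\bar a$, $z_0=d_a$, $z_1=L$ and $R'=144\,C_1L$. For small $\rho$, (2.14) holds on at least half of $\Lambda$.

By Vitali's covering lemma, at each depth the set of such $y$ has area at most $C$ times that of a disjoint family of clean discs. Each disc has its centre in $[0,w]^2$ and radius at most $Cw$, so a fixed fraction of it lies in $[0,w]^2$. Thus $|\Lambda\setminus G|\ge c|\Lambda|$, where $c$ depends only on $C_1$.

**Step 4: (Proof of (c), one scale)** Let $\lambda=1+70\eta^{1/3}$. Let $S$ be the union of all clean discs, each dilated by $\lambda$ about its centre within its plane.

By the theorem of Bezdek and Connelly [2], the area of a finite union of discs with arbitrary radii does not increase if the centres are rearranged so that none of their mutual distances increases. Applying this to the map $y\mapsto y/\lambda$ and rescaling, we see that our dilation multiplies the area at each depth by at most $\lambda^2$. Since $G$ avoids the clean discs,
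$$|G\cap S|\le C\eta^{1/3}|\Lambda|.\tag{2.15}$$

Fix $a\le\bar a$, a large $M$, and a level $R'\in[Md_a,2Md_a]$. Let $\mathcal X$ be the union, over all runs of level $q\ge R'$, of the two sets
$$\{|y-Y|\le40q,\ \ |z-Z^\pm|\le3d_a+20\rho q\}.$$
Counting the runs of each level gives $|\mathcal X|\le C_\eta(M^{-1}+\rho\log L)|\Lambda|$.

Let $(y,z)\in\Lambda\setminus(\mathcal X\cup S)$ with $z\in[z_0,z_0+d_a]$, where $z_0$ is a positive multiple of $d_a$. We claim that the drop followed in Step 2 reaches depth $z_0+d_a$ with radius less than $R'$.

Otherwise, let $F$ be the first drop in the sequence with radius at least $R'$, taken at the moment it enters the sequence. Let $q,Y,Z^\pm$ belong to its run. By (2.13) and Lemma 2.1, $|y-Y|\le40q$, and the depth of $F$ is within $2d_a+10\rho q$ of $z$. Since $(y,z)\notin\mathcal X$, the depth $z$ lies in the range in (2.12), and the depth of $F$ is not $Z^-$.

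*Case 1: $F$ is the first drop of the sequence.* Then $|y-Y|\le30R_a+(1+7\eta)q\le(1+8\eta)q$.

*Case 2: $F$ has a parent in the sequence, of radius $r<R'$.* Since $F$ does not start its run, its other parent has level $q$. Hence $r^3\le4\eta q^3$. By (2.13), $|y-Y|\le37r+(1+7\eta)q$.

In both cases $|y-Y|\le\lambda(1-7\eta)q$, that is, $(y,z)\in S$. This contradiction proves the claim. By Step 2, (2.14) holds on $\Lambda\setminus S$ outside a set of volume at most $\omega|\Lambda|$, where
$$\omega=C_\eta\big(M^{-1}+\rho M+\rho\log L\big)+o(1).$$

**Step 5: (Proof of (c), many scales)** Apply Step 4 with $a_i=14^{i-p}\bar a$ for $i=1,\dots,p$. Let $G'$ be $G\setminus S$ with the $p$ exceptional sets removed, and let $G'_z$ be its section at depth $z$. Let $U_i$ be the union of the discs that (2.14) provides for $a=a_i$ and $y\in G_z'$. Vitali's lemma gives $|U_i|\ge c|G'_z|$.

Since $G'$ avoids $S$, the set $U_i$ is at distance at least $\eta^{1/3}R_{a_i}$ from $G'_z$. For $i'>i$, the set $U_{i'}$ lies within distance $CMd_{a_{i'}}=o(R_{a_i})$ of $G'_z$. So the $U_i$ are disjoint, and $|G'_z|\le Cw^2/p$. Together with (2.15), this gives
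$$|G|/|\Lambda|\le C/p+C\eta^{1/3}+p\,\omega .$$
Choose $p$ large and $\eta$ small, then $M$ large, and finally $\rho_0$ small. Since $\rho\log L\le\rho_0$, the right side is as small as we wish. ∎

## A Construction of the seed

**Lemma A.1.** *Let $\eta>0$ be small, let $\delta$ and $V$ be as in the proof of Proposition 2.6, and put*
$$V'=\{|y|\le3\delta/2,\ \ |z+\delta^3|\le\delta^3/2\}.$$
*For small $\rho$ there is an event for the droplets of $V$, of probability at least $e^{-\eta n}$, with the following property. If these droplets evolve alone, with any order of mergers, then by time $1/n$ they form a single drop of radius $(1+O(\eta))\delta$ with $|Y|\le\eta\delta$. Until then all their drops lie in $V'$.*

*Proof.* Let $v_-=\min\operatorname{supp}\nu$ and $k=\lceil n\delta^3/v_-\rceil$. Call a droplet *light* if $v\le v_-+\eta$, and *heavy* if $v\ge v_-+2\eta$. Both types have positive probability, and $k$ light droplets have total mass $(1+O(\eta))\delta^3$. In both cases below we require $V$ to contain only the droplets listed. This costs a factor $e^{-n|V|}\ge e^{-Cn\delta^5}$.

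**Case 1: $\rho\ge n^{-4}$.** Place $k$ light droplets in the $\|\cdot\|$-ball of radius $\eta\delta$ about $(0,-\delta^3)$. The mean number of light droplets there is at least $c_\eta\rho k$, so this costs a factor at least $(c_\eta\rho)^k$. This is sufficient, because
$$\delta^3\log(1/\rho)\le\rho^{3/8}\log(1/\rho)+4(\log n)^{-2}.$$

After the mergers at time $0$, the drops are disjoint balls whose centres still lie in the ball of radius $\eta\delta$. If $r$ is the largest radius, comparing volumes gives $(r+\eta\delta)^3\ge\delta^3$. Hence the largest drop covers all the centres, and it is the only drop. All drops involved lie in $V'$, since $\rho\le\delta^8$.

**Case 2: $\rho<n^{-4}$.** Here $\delta=1/\log n$. For $i=0,\dots,k$ place one droplet in
$$\{|y|\le\tfrac12n^{-1/3},\ \ 2in^{-3}\le z+\delta^3\le(2i+1)n^{-3}\}.$$
Require droplet $0$ to be heavy, and the others to be light with $v_1\le\dots\le v_k$. This costs a factor at least
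$$(c_\eta n^{-3})^{k+1}/k!\ge\exp\big(-C_\eta n/(\log n)^2\big).$$

The light droplets never approach each other. The drop containing droplet $0$ is faster than each of them by at least $c_\eta n^{-2/3}$. It cannot pass one without meeting it, because all radii are at least $n^{-1/3}$. Vertical extents and jumps are $O(n^{-4})$, which is much smaller than the gaps. So this drop collects the light droplets one after another, within time $C_\eta kn^{-3+2/3}\le1/n$. No depth changes by more than $2/n$ in this time, so all drops remain in $V'$. ∎
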